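\documentclass[12pt,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fM}{\mathfrak M}
\newcommand{\sK}{\mathsf K}
\newcommand{\sI}{\mathsf I}
\newcommand{\sB}{\mathsf B}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\tV}{\widetilde V}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
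\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\title[The exact kernel of the mapping class group action]{The exact kernel of the mapping class group action on the cohomology of $\SL_n$ character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which mapping classes act trivially on the rational intersection cohomology of the twisted $\SL_n$ character variety of a surface, in every genus $g\ge2$, rank $n$ and degree $d$. When $(n,d)=1$ they are exactly those acting trivially on the cohomology of the mod $n$ homology cover, which Larsen had proved up to finite index. In that case we also compute the representation itself, find its algebraic monodromy group in the remaining genus two cases, and show that it is thin exactly when $g=2$ and $(n,6)\neq1$. The main tool is a version of the Schiffmann--Mellit count of Higgs bundles weighted by a character of the determinant.
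\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$ with a marked point $p$, and let $n\ge2$ and $d$ be integers, not necessarily coprime. The group $\Mod:=\Mod(\Sigma\setminus p)$ acts on the character variety
$$M^{\SL}:=\Big\{A_1,B_1,\dots,A_g,B_g\in\SL_n(\CC):\ \prod_i[A_i,B_i]=e^{2\pi i d/n}\Big\}/\!\!/\PGL_n(\CC),$$
and hence on its intersection cohomology $IH^*(M^{\SL})$. When $(n,d)=1$ the variety is smooth and this is ordinary cohomology.

Put $\Gamma:=H_1(\Sigma,\ZZ/n)$, let $\tS\to\Sigma$ be the cover with group $\Gamma$, and let $\Mod[n]$ be the kernel of the action of $\Mod$ on $\Gamma$. We lift each mapping class to $\tS$ so that it fixes a chosen point above $p$. A character $\chi\in\hat\Gamma$ gives an eigenspace $V_\chi\subset H^1(\tS,\CC)$ and a cyclic cover $\Sigma_\chi:=\tS/\ker\chi$. The stabilizer $\Mod_\chi$ of $\chi$ acts on both.

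For $(n,d)=1$, Larsen \cite[Theorem 1.1]{Lar} showed that the kernels of the actions on $H^*(M^{\SL},\ZZ)$ and $H^1(\tS,\ZZ)$ are commensurable. We remove both the finite index ambiguity and the coprimality hypothesis.

\begin{theorem}\label{thm:kernel}
\begin{enumerate}
\item If $(n,d)=1$, the actions of $\Mod$ on $H^*(M^{\SL},\QQ)$ and on $H^1(\tS,\ZZ)$ have the same kernel.
\item For arbitrary $d$, a mapping class $f$ acts trivially on $IH^*(M^{\SL},\QQ)$ if and only if $f\in\Mod[n]$ and, for every $\chi$ of order $n$, it acts on $H^1(\Sigma_\chi,\ZZ)$ as a deck transformation $t_\chi$ with $t_\chi^d=1$. The only exception is $g=n=2$ with $d$ even, where the kernel is $\Mod[2]$.
\end{enumerate}
\end{theorem}

Pushing $p$ around a loop acts on $H^1(\tS)$ as a deck transformation. Thus (2) shows that the equality in (1) fails whenever $(n,d)>1$.

Using work of Looijenga \cite{Loo}, Larsen also found the algebraic monodromy group, that is, the identity component of the Zariski closure of the image, provided $g>2$ or $(n,6)=1$. We settle the other cases. Write $\Sp_\Gamma$ for the centralizer of $\Gamma$ in the symplectic group.

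\begin{corollary}\label{cor:monodromy}
Let $(n,d)=1$. The images of $\Mod$ in $\GL(H^*(M^{\SL},\QQ))$ and $\GL(H^1(\tS,\QQ))$ have isomorphic Zariski closures, compatibly with the maps from $\Mod$. For all $g,n\ge2$, the algebraic monodromy group is the commutator subgroup of $\Sp_\Gamma(H^1(\tS,\CC))$. The image is arithmetic if $g>2$ or $(n,6)=1$, and is thin otherwise.
\end{corollary}

Both results come from a formula for the representation. The group $\Gamma$ acts on $M^{\SL}$ by tensor product with $n$-torsion flat line bundles, which splits $IH^*(M^{\SL},\CC)$ into eigenspaces permuted by $\Mod$. Let $M_r^{\PGL}(\Sigma_\chi)$ be the degree one $\PGL_r$ character variety of $\Sigma_\chi$. Its cohomology is generated by tautological classes \cite{Mar}, so it is an algebraic representation of $\Sp(H^1(\Sigma_\chi,\CC))$. In particular it carries commuting actions of $\Mod_\chi$ and of the deck group.

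\begin{theorem}\label{thm:rep}
Let $\chi\in\hat\Gamma$ have order $m$. Put $r=n/m$, $c=(g-1)n(n-r)$ and $P_\chi=\bigoplus_{j=1}^{m-1}V_{\chi^j}$. If $(r,d)=1$, there is an isomorphism of graded $\Mod_\chi$-representations
$$IH^{*+2c}(M^{\SL},\CC)_\chi\cong\Big(\bigwedge\nolimits^{\!*}P_\chi\otimes H^*(M_r^{\PGL}(\Sigma_\chi),\CC)\Big)_{\chi^{-d}}.$$
If $(r,d)>1$, the same holds in degrees $*<4m(g-1)(r-1)-2$.
\end{theorem}

For $(n,d)=1$, inducing from the groups $\Mod_\chi$ gives the whole representation of $\Mod$.

In the coprime case the underlying equality of dimensions is known. It is a form of the Hausel--Thaddeus conjecture \cite{HT}, proved by Groechenig--Wyss--Ziegler \cite{GWZ} and refined to an endoscopic decomposition by Maulik--Shen \cite{MS}. Larsen carried out the Maulik--Shen construction in families, after several finite base changes. These base changes are the reason that the result of \cite{Lar} holds only up to finite index. In rank two, Daskalopoulos--Wentworth--Wilkin \cite{DWW} had described the Torelli action on equivariant cohomology by Prym representations.

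We proceed differently. In \S\ref{sec:count} we count Higgs bundles over a finite field with a weight depending on the determinant, adapting the methods of Schiffmann \cite{Sch16}, Mozgovoy--Schiffmann \cite{MoS} and Mellit \cite{Mel20}. The new observation is that only Jordan types with all parts divisible by $m$ contribute, and that their contributions assemble into Mellit's series for the cyclic cover. In \S\ref{sec:monodromy}, Chebotarev's theorem turns the count into monodromy with no base change. The non-coprime case also uses a theorem of Davison, Hennecart and Schlegel Mejia \cite{DHS}.

Two things are not addressed. When $(r,d)>1$ we identify the representation only in the stated range, which suffices for the kernel. Also, we say nothing about torsion classes. For $(n,d)=1$ the kernel on $H^*(M^{\SL},\ZZ)$ has finite index in the rational kernel, so Theorem \ref{thm:kernel} contains Larsen's theorem. The two kernels agree if there is no torsion. Absence of torsion is asserted in \cite{GS}, but we neither use nor verify it.

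\section{Twisting the Schiffmann--Mellit formula}\label{sec:count}

\subsection{Set-up and notation}
Let $C/\FF_q$ be a smooth projective geometrically connected curve of genus $g\geq2$ with a rational point $p$. Fix $\overline\QQ_\ell\cong\CC$. Let $\cL$ be a rank one local system on $C$ of geometric order $m\ge1$, with trivial Frobenius at $p$. Class field theory attaches to it a character $\xi:\Pic(C)\to\mu_m$ with $\xi(\cO(p))=1$. If $m\nmid j$, then $\xi^j$ is nontrivial on $\Pic^0(C)$.

Put $x:=\xi z^{\deg}$, with $z$ a formal variable. For a quasi-character $y$ of $\Pic(C)$ we write $y(F):=y(\det F)$ and $L(y):=\sum_{D\ge0}y(\cO(D))$, and we abbreviate $y\,q^{k\deg}$ to $yq^k$.

Let $V_j:=H^1(C_{\overline\FF_q},\cL^j)$ and $\tV:=\bigoplus_{j\in\ZZ/m}V_j$. This is the first cohomology of a cyclic cover of genus $h:=m(g-1)+1$, and $V_j$ is dual to $V_{-j}$. Let $\mathbf G\subset\GSp(\tV)$ be the subgroup preserving each $V_j$. Choose coordinates $q,\alpha_1,\dots,\alpha_h$ on a maximal torus so that:
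\begin{itemize}
\item the weights of $\tV$ are the $\alpha_i$ and the $q/\alpha_i$;
\item $\alpha_i$ is a weight of $V_{j_i}$, with $j_i=0$ for $i\le g$ and $0<j_i<m$ for $i>g$.
\end{itemize}
Grade Laurent polynomials by $\ZZ/m$ with $\deg q=0$ and $\deg\alpha_i=j_i$, and write $P^{(d)}$ for the degree $d$ part of $P$. Characters of $\mathbf G$ are evaluated at Frobenius. The operations $\Exp$ and $\Log$ are formed with the Adams operations $\psi_k$, which raise every variable to the $k$th power. On $q$ and the $\alpha_i$ this corresponds to extending scalars to $\FF_{q^k}$.

For a partition $\mu$, with arm and leg lengths $a=a(s)$ and $l=l(s)$, put
$$N_\mu(u):=\prod_{s\in\mu}(w^{a}-u^{-1}q^{l+1})(w^{a+1}-uq^{l}),$$
and define $H_{h,r}$ by
$$\sum_{r\ge1}H_{h,r}T^r=(q-1)(1-w)\Log\sum_\mu T^{|\mu|}\frac{\prod_{i=1}^hN_\mu(\alpha_i)}{N_\mu(1)}.$$
By \cite[Theorem 1.1]{Mel20}, $H_{h,r}$ is a Laurent polynomial and $A_{h,r}:=H_{h,r}|_{w=1}$ is Schiffmann's polynomial. In particular $A_{h,r}$ is a virtual character of $\GSp_{2h}$.

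For $\nu\in\QQ$ let
$$\Theta_\nu(T):=\sum_{(E,\theta)}q^{(1-g)(\rk E)^2}\frac{\xi(\det E)}{|\Aut(E,\theta)|}T^{\rk E},$$
summed over the semistable Higgs bundles of slope $\nu$, including $0$. The goal of this section is the following formula.

\begin{theorem}\label{thm:count}
We have
$$\Theta_\nu(T)=\Exp\Big(\frac q{q-1}\sum_{r\ge1,\ mr\nu\in\ZZ}A_{h,r}^{(mr\nu)}T^{mr}\Big).$$
\end{theorem}

\subsection{Nilpotent endomorphisms}
Call a coherent sheaf \emph{positive} if its Harder--Narasimhan slopes are $\ge0$. Positivity passes to quotients and extensions, and there are finitely many positive sheaves of given rank and degree. For a partition $\lambda$, put
$$Z_\lambda(x):=\sum_{(F,\theta)}\frac{x(F)}{|\Aut(F,\theta)|},$$
where $F$ is positive and $\theta$ is a nilpotent endomorphism whose generic Jordan blocks have sizes $\lambda_i$.

Let $r_j$ be the number of parts of $\lambda$ equal to $j$. We write $r_{>j}$, $r_{[i,j]}$, etc.\ for partial sums, and set
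$$e(\lambda):=\sum_{i,j}\min(i,j-1)r_ir_j,\qquad y_j:=x^jq^{r_{>j}-r_{<j}}.$$
Finally, let
$$E_\lambda(x):=\sum_{(\bar H,S_\bullet)}\frac{\prod_jy_j(S_j/S_{j-1})}{|\Aut(\bar H,S_\bullet)|},$$
summed over positive vector bundles $\bar H$ with an exhaustive flag of subbundles such that $\rk S_j/S_{j-1}=r_j$. The next statement is Schiffmann's factorization \cite[\S\S3, 5]{Sch16}, with the determinant retained.

\begin{prop}\label{prop:factor}
We have
$$Z_\lambda(x)=Z_\varnothing(x)\,q^{(g-1)e(\lambda)}E_\lambda(x)\prod_{s\in\lambda,\ a(s)>0}L\big(x^{a(s)}q^{-l(s)-1}\big).$$
\end{prop}

\begin{proof}
The volume of a groupoid means $\sum1/|\Aut|$, and $\langle\,,\rangle$ is the Euler form.

\emph{Step 1: reduction to filtered sheaves.} Put $H_k:=\theta^kF/\theta^{k+1}F$, $H:=H_0$ and $G_j:=\ker(\theta^j:H\to H_j)$. Then $G_j/G_{j-1}$ has rank $r_j$, and $\det F=\bigotimes_j\det(G_j/G_{j-1})^{j}$. Moreover $F$ is positive if and only if $H$ is.

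Given $F':=\theta^{k+1}F$, the sheaf $\theta^kF$ is an extension of $\cO[\theta]$-modules of $H_k$ by $F'$ which induces the projection $H_k\to H_{k+1}$. Let $F''$ be the kernel of $\theta$ on $F'$; it has the same rank and degree as $H_{k+1}$. From $R\Hom_{\cO[\theta]}(H_k,F')=R\Hom(H_k,[F'\xrightarrow{\theta}F'])$ we get $\Hom_{\cO[\theta]}(H_k,F')=\Hom(H_k,F'')$ and
$$0\to\Ext^1(H_k,F'')\to\Ext^1_{\cO[\theta]}(H_k,F')\to\Hom(H_k,H_{k+1})\to0.$$
So these extensions have volume $q^{-\langle H_k,H_{k+1}\rangle}$. With $d_j:=\deg G_j/G_{j-1}$, Riemann--Roch gives
$$-\sum_k\langle H_k,H_{k+1}\rangle=(g-1)e(\lambda)+\sum_j(r_{>j}-r_{<j})d_j.$$
Therefore
\begin{equation}\label{eq:filtered}
Z_\lambda(x)=q^{(g-1)e(\lambda)}\sum_{(H,G_\bullet),\ H\text{ positive}}\frac{\prod_jy_j(G_j/G_{j-1})}{|\Aut(H,G_\bullet)|}.
\end{equation}

\emph{Step 2: removing torsion.} Let $Q_j$ be the torsion of $G_j$, put $\bar G_j:=G_j/Q_j$, and let $\bar H$ be $H$ modulo torsion. Since $\Ext^1(\bar G_i,Q_j)=0$, the filtered extensions of $\bar G_\bullet$ by $Q_\bullet$ have volume
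$$\prod_j\frac{|\Hom(\bar G_{j-1},Q_j)|}{|\Hom(\bar G_j,Q_j)|}=q^{-\sum_jr_{\ge j}\deg(Q_j/Q_{j-1})}.$$
Filtered torsion sheaves with given graded pieces have volume $1$. Hall's identity says that $\sum_Qy(Q)/|\Aut Q|=\prod_{k\ge1}L(yq^{-k})$, where $Q$ runs over torsion sheaves. Put $\Phi_a(N):=\prod_{k=1}^NL(x^aq^{-k})$. Since $y_aq^{-r_{\ge a}}=x^aq^{-r_{[1,a]}}$, the torsion contributes the factor
$$\prod_{a\ge1}\Phi_a(\infty)/\Phi_a(r_{[1,a]}).$$
In particular $Z_\varnothing=\prod_a\Phi_a(\infty)$.

\emph{Step 3: saturating.} Fix the saturations $S_j\subset\bar H$ of the $\bar G_j$, and choose the $\bar G_j$ in decreasing order of $j$. Then $\bar G_j$ is an arbitrary full rank subsheaf of $\bar G_{j+1}\cap S_j$. This bundle has a flag cut out by the $S_i$ with $i\le j$. In its $i$th graded piece, $\bar G_j$ induces a full rank subsheaf whose quotient has some divisor $D_{ij}$. The number of $\bar G_j$ inducing given subsheaves is $q^{\sum_ir_{[i+1,j]}\deg D_{ij}}$, and
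$$\det\bar G_j=(\det S_j)\Big(-\sum_{i\le j\le k}D_{ik}\Big).$$
So $D_{ij}$ is weighted by
$$y_{j+1}\,y_i^{-1}q^{r_{[i+1,j]}}=x^aq^{-r_{[i,i+a]}},\qquad a:=j+1-i.$$
The sum of $y(D)$ over the full rank subsheaves of a rank $r_i$ bundle is $\prod_{b=0}^{r_i-1}L(yq^b)$. Hence the pair $(i,j)$ contributes $\Phi_a(r_{[i,i+a]})/\Phi_a(r_{[i+1,i+a]})$, and the sum over $(\bar H,S_\bullet)$ contributes $E_\lambda(x)$.

The factors involving $\Phi_a$ multiply to
$$\Phi_a(\infty)\prod_{i\ge1}\frac{\Phi_a(r_{[i,i+a]})}{\Phi_a(r_{[i,i+a-1]})}.$$
As $s$ runs over the boxes of arm length $a$ in column $i$, the number $l(s)+1$ runs from $r_{[i,i+a-1]}+1$ to $r_{[i,i+a]}$. This gives the formula.
\end{proof}

\begin{lemma}\label{lem:vanish}
If some part of $\lambda$ is not divisible by $m$, then $Z_\lambda(x)=0$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the spherical Hall algebra of $C$. It is generated by the characteristic functions of $\Pic^e(C)$ and of the torsion sheaves of degree $e$. It contains the characteristic function of every Harder--Narasimhan stratum \cite{Sch11}, and hence the characteristic function $\mathbf 1^+$ of the positive sheaves of given rank and degree. It is also stable under each graded component of the coproduct \cite[\S4.11]{Sch06}.

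Define $\int_j\phi:=\sum_F\phi(F)\xi^j(\det F)/|\Aut F|$. Fix the degrees $d_j$ in \eqref{eq:filtered}. Up to a monomial, the corresponding partial sum is obtained by applying $\bigotimes_j\int_j$ to the component of the iterated coproduct of $\mathbf 1^+$ with classes $(r_j,d_j)$.

By Riedtmann's formula, $\int_j$ is multiplicative on homogeneous elements up to a power of $q$. If $m\nmid j$, it kills the characteristic function of each $\Pic^e(C)$, and so it kills all elements of $\mathcal H$ of positive rank. By hypothesis there is such a $j$ with $r_j>0$.
\end{proof}

Let $\Omega_\mu(w)$ be the value of $Z_\mu/Z_\varnothing$ for $\xi=1$ and $z=w$. This is the term of Schiffmann's series indexed by $\mu$ (\cite[\S5]{Sch16}, \cite[\S5]{MoS}), a universal rational function of $q,w,\alpha_1,\dots,\alpha_g$.

\begin{corollary}\label{cor:Z}
We have
$$\bar Z:=\sum_\lambda\frac{Z_\lambda(x)}{Z_\varnothing(x)}T^{|\lambda|}=\sum_\mu T^{m|\mu|}\,\Omega_\mu(z^m)\prod_{i=g+1}^hN_\mu(\alpha_iz^{j_i})\Big|_{w=z^m}.$$
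\end{corollary}

\begin{proof}
By Lemma \ref{lem:vanish} we may take $\lambda=m\mu=(m\mu_1,m\mu_2,\dots)$. We compare Proposition \ref{prop:factor} for $(\lambda,x)$ and for $(\mu,w^{\deg})$, where $w=z^m$. As $\xi^m=1$, the two series $E$ coincide. Also
$$e(m\mu)-e(\mu)=(m-1)\sum_{s\in\mu}(2l(s)+1).$$
A box of $\mu$ with arm $a$ and leg $l$ gives $m$ boxes of $\lambda$, with arms $ma+j$ for $0\le j<m$ and leg $l$. Those with $j=0$ reproduce the $L$-factors for $\mu$. The others, together with the extra power of $q$, give
$$q^{(g-1)(m-1)(2l+1)}\prod_{j=1}^{m-1}\det\big(1-q^{-l-1}z^{ma+j}\,\mathrm{Frob}\mid V_j\big).$$
Group the eigenvalues into the $h-g=(g-1)(m-1)$ pairs consisting of $\alpha_i$ on $V_{j_i}$ and $q/\alpha_i$ on $V_{m-j_i}$. With $u=\alpha_iz^{j_i}$, the $i$th pair contributes
$$q^{2l+1}(1-uq^{-l-1}w^a)(1-u^{-1}q^{-l}w^{a+1})=(w^a-u^{-1}q^{l+1})(w^{a+1}-uq^l).\qedhere$$
\end{proof}

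\subsection{Passing to the cyclic cover}
The next lemma is Mellit's \cite[Theorem 5.2]{Mel20} when $h=g$. His argument allows extra variables.

\begin{lemma}\label{lem:mellit}
Let $R:=\QQ(q)[w^{\pm1},\alpha_1^{\pm1},\dots,\alpha_h^{\pm1}]$, and define $H'_r$ by
$$\sum_{r\ge1}H'_rT^r=(q-1)(1-w)\Log\sum_\mu T^{|\mu|}\Omega_\mu(w)\prod_{i=g+1}^hN_\mu(\alpha_i).$$
Then $H'_r\in R$ and $H'_r|_{w=1}=A_{h,r}$.
\end{lemma}

\begin{proof}
Put $c_\mu:=\prod_{i=1}^hN_\mu(\alpha_i)/N_\mu(1)$, and let $\tilde H_\mu[X]$ be the modified Macdonald polynomials. We use three results.
\begin{enumerate}
\item The series $\mathbb H:=(w-1)\Log\sum_\mu c_\mu\tilde H_\mu[X]$ has coefficients in $R$ \cite{Mel18}.
\item We have $\Omega_\mu=f_\mu\prod_{i\le g}N_\mu(\alpha_i)/N_\mu(1)$ for an explicit $f_\mu$, and $N_\mu(1)\Omega_\mu$ is a Laurent polynomial. Replacing $\alpha_i^{-1}$ by $v\alpha_i^{-1}$ for $i\le g$ turns $f_\mu$ into a series $f_\mu(v)=1+O(v)$ whose coefficients are regular functions of $\mu$ in the sense of \cite[Definition 5.1]{Mel20}. See \cite[Propositions 3.1 and 4.4, Corollary 4.3, and the proof of Theorem 5.2]{Mel20}.
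\item For any $c_\mu$ with $c_\varnothing=1$ satisfying (1), and any $f_\mu(v)=1+O(v)$ with regular coefficients, the series $(w-1)\Log\sum_\mu c_\mu f_\mu(v)\tilde H_\mu[X]-\mathbb H$ has coefficients in $(w-1)R$ \cite[Lemma 5.1]{Mel20}.
\end{enumerate}
Apply (3) and specialize $X=T$, so that $\tilde H_\mu[X]=T^{|\mu|}$. The coefficient of $v^k$ in $f_\mu(v)$ is homogeneous of degree $-k$ in $\alpha_1,\dots,\alpha_g$. We may therefore set $v=1$ and obtain an identity of Laurent series in $\alpha_1^{-1},\dots,\alpha_g^{-1}$. It shows that the coefficient of each monomial in the $\alpha_i$ in $H'_r-H_{h,r}$ lies in $(w-1)\QQ(q)[w^{\pm1}]$. By (2), only finitely many monomials occur.
\end{proof}

The denominators of $H'_r$ are products of powers of $q$ and of factors $q^k-1$, so it can be evaluated at prime powers.

\begin{corollary}\label{cor:log}
Fix $n$. The coefficient of $T^nz^d$ in $\Log\bar Z$ is zero if $m\nmid n$. If $n=mr$ and $d\gg0$, it is $A_{h,r}^{(d)}/(q-1)$.
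\end{corollary}

\begin{proof}
The substitution $(T,w,\alpha_i)\mapsto(T^m,z^m,\alpha_iz^{j_i})$ commutes with Adams operations. By Corollary \ref{cor:Z}, the coefficient of $T^{mr}$ in $\Log\bar Z$ is
$$\frac{H'_r(q,z^m,\alpha_iz^{j_i})}{(q-1)(1-z^m)}.$$
For $d\gg0$, extracting the coefficient of $z^d$ adds up the coefficients of $z^e$ in the numerator over all $e\equiv d\pmod m$. By Lemma \ref{lem:mellit} their sum is $A_{h,r}^{(d)}$.
\end{proof}

\subsection{Semistable Higgs bundles}
We now follow the strategy of \cite{MoS}.

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $\Xi$ be the sum of $q^{(1-g)(\rk E)^2}x(E)T^{\rk E}/|\Aut(E,\theta)|$ over all Higgs sheaves with $E$ positive. Serre duality gives
$$|\Hom(E,E\otimes\omega_C)|=q^{(g-1)(\rk E)^2}|\Hom(E,E)|.$$
So $\Xi$ counts positive sheaves with an arbitrary endomorphism, with weight $x(E)T^{\rk E}$.

Decompose an endomorphism into primary parts indexed by the closed points of $\mathbb A^1$. The part at a point of degree $k$ is the pushforward of a positive sheaf with a nilpotent endomorphism on $C_{\FF_{q^k}}$. Its determinant is the norm of the determinant upstairs, and $\xi\circ\mathrm{Nm}$ is the character attached to $\cL$ over $\FF_{q^k}$. Hence
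\begin{equation}\label{eq:Xi}
\Xi/\Xi|_{T=0}=\prod_{b\in|\mathbb A^1|}\psi_{\deg b}\bar Z=\Exp(q\Log\bar Z).
\end{equation}

Fix $n$ and work modulo $T^{n+1}$. By boundedness, there is $N>0$ such that every semistable Higgs bundle of rank $\le n$ and slope $>N$ is positive. Split a Higgs sheaf, by its Harder--Narasimhan filtration as a Higgs sheaf, into its torsion, its semistable factors of slope $>N$, and a quotient with all slopes $\le N$. The sheaf is positive if and only if this last quotient is.

If $E',E''$ are Higgs sheaves with $\Hom(E',E'')=0$, then $\Ext^2(E'',E')=0$ by Serre duality \cite[\S2.2]{MoS}. The extensions of $E''$ by $E'$ then have volume $q^{(2g-2)\rk E'\rk E''}$. It follows that
$$\Xi/\Xi|_{T=0}\equiv\Xi_{\le N}\prod_{N<\nu<\infty}\Theta_\nu(Tz^\nu),$$
where $\Xi_{\le N}$ involves only monomials $T^az^b$ with $b\le Na$.

Take logarithms and compare the terms of slope $\nu$ with \eqref{eq:Xi}. By Corollary \ref{cor:log}, the theorem holds modulo $T^{n+1}$ for $\nu\gg0$. Both sides are unchanged by $\nu\mapsto\nu+1$; on the left, tensor with $\cO(p)$. This proves the theorem.
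\end{proof}

\section{The monodromy representation}\label{sec:monodromy}

We return to the notation of the introduction. For a pointed curve $(C,p)$ with Jacobian $J$, let $\fM_{n,d}$ be the stack of semistable Higgs bundles and $\varpi:\fM_{n,d}\to M_{n,d}$ its moduli space. Let $\check M\subset M_{n,d}$ be the trace-free locus with determinant $\cO(dp)$. The group $\Gamma=J[n]$ acts on $\check M$ by tensor product. We prove our results for the monodromy on $IH^*(\check M)$, and identify it with the action on $IH^*(M^{\SL})$ in \S\ref{subsec:betti}.

\subsection{From Frobenius to monodromy}
Fix $\chi\in\hat\Gamma$ of order $m$. Let $\cL$ be the $\chi$-eigensheaf of $[n]_*\CC$ on $J$. We pull it back to $C$ by $a\mapsto\cO(a-p)$, and to the Higgs moduli spaces of every rank by $E\mapsto(\det E)(-(\deg E)p)$. Then $V_j=V_{\chi^j}$ and $\tV=H^1(C_\chi)$, where $C_\chi$ is the cyclic cover. The deck group acts on the degree $e$ part of a representation of $\mathbf G$ by $\chi^e$.

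The moduli stack of triples $(C,p,\chi)$ over $\QQ(\mu_n)$ is smooth and geometrically connected, and its topological fundamental group is $\Mod_\chi$. Its generic point has no automorphisms. Let $k$ be its function field. All of the above is defined over $k$, so $\mathrm{Gal}(\bar k/k)$ acts on the $\ell$-adic cohomology groups. The image of the geometric Galois group is the closure of the image of $\Mod_\chi$.

Fix the slope $\nu=d/n$. For $n'\ge1$ with $n'\nu\in\ZZ$, put $D_{n'}:=2(g-1)n'^2$ and
$$\sK^i_{n'}:=H_c^{D_{n'}-i}(\fM_{n',n'\nu},\cL)^\vee(-D_{n'}/2),\qquad \sI_{n'}:=H^*(M_{n',n'\nu},\IC\otimes\cL^{-1}).$$
Here $\IC$ is perverse and normalized to have weight zero. We need the following theorem of Davison, Hennecart and Schlegel Mejia, which applies because $g\ge2$. We use it only on a single complex curve, and it is not needed when $(n,d)=1$.

\begin{fact}[{\cite[\S1.2]{DHS}}]\label{fact:DHS}
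There is an isomorphism of complexes of mixed Hodge modules
$$\bigoplus_{n'\ge0}\varpi_*\mathbb D\QQ_{\fM_{n',n'\nu}}[-D_{n'}](-D_{n'}/2)\cong\Sym\Big(\mathrm{Lie}\Big(\bigoplus_{n'\ge1}\IC(M_{n',n'\nu})\Big)\otimes H^*(B\GG_m)\Big).$$
The symmetric algebra and the free Lie algebra are formed using convolution along the direct sum map. In particular, the left side is pure.
\end{fact}

It follows, as in \cite{Dav}, that $\sK_{n'}^i$ and $\sI_{n'}^i$ are pure of weight $i$. Indeed, pull back to the finite \'etale cover of $M_{n',n'\nu}$ that trivializes $\cL$, and push forward along the proper Hitchin map. The result is pure and equivariant for a contracting $\GG_m$-action on the Hitchin base, so it has pure cohomology. The Hodge and $\ell$-adic weights agree \cite{Del75}. Moreover $\sI_{n'}^i$ is a summand of a polarizable variation of pure Hodge structure on a dense open set of the base. It is therefore a semisimple representation of $\Mod_\chi$ \cite[\S4.2]{Del71}, and so is every algebraic representation of $\mathbf G$.

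Put $\delta_r:=(h-1)r^2+1$ and
$$W_r:=H^*(M_{r,1}(C_\chi))=\bigwedge\nolimits^{\!*}\tV\otimes H^*(M_r^{\PGL}(\Sigma_\chi)).$$
By \cite{Mar} this is a graded representation of $\Sp(\tV)$. We extend it to $\GSp(\tV)$ by letting a scalar $t$ act by $t^i$ in degree $i$. When $mr\nu\in\ZZ$, define
$$\sB_r:=(W_r)_{\chi^{-mr\nu}}[2\delta_r].$$
It lives in degrees $\ge-2\delta_r$. Let $u$ be a variable of degree two.

\begin{prop}\label{prop:stack}
Up to semisimplification, $\sK_{n'}$ is isomorphic as a graded $\Mod_\chi$-representation to the rank $n'$ part of the graded symmetric algebra
$$\Sym\Big(\bigoplus_r\sB_r\otimes\CC[u]\Big),$$
where $\sB_r$ has rank $mr$.
\end{prop}

\begin{proof}
Write $\fM_{n',n'\nu}=[X/\GL_N]$ with $X$ of finite type over $k$. Spread this presentation out over a finite type $\ZZ$-scheme with function field $k$, and shrink the base so that the groups $H^i_c(X,\cL)$ are lisse and commute with base change.

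At each closed point, the trace of Frobenius on $H_c^*(X,\cL)$ is $|\GL_N(\FF_q)|$ times the weighted count in Theorem \ref{thm:count}. By Chebotarev's theorem, that formula determines the class of $H^*_c(X,\cL)$ in the Grothendieck ring of Galois representations. Complete this ring with respect to weights, and write $[\,\cdot\,]$ for the alternating sum of a graded representation. The Leray spectral sequence gives
$$[H_c^*(X,\cL)]=[H_c^*(\fM_{n',n'\nu},\cL)]\,[H_c^*(\GL_N)].$$
Dividing and dualizing, we obtain
\begin{equation}\label{eq:class}
1+\sum_{n'}[\sK_{n'}]T^{n'}=\Exp\Big(\frac1{1-q}\sum_r\big(A_{h,r}^{(mr\nu)}\big)^\vee T^{mr}\Big).
\end{equation}
By purity, the weight $i$ part of $[\sK_{n'}]$ is $(-1)^i$ times the class of $\sK^i_{n'}$.

To interpret the right side, apply \eqref{eq:class} to the generic curve of genus $h$, with trivial character and slope $1/r$. In rank $r$ the stack is a $\GG_m$-gerbe over the smooth variety $M_{r,1}$, of dimension $2\delta_r$. Since $\Sp_{2h}(\ZZ)$ is Zariski dense in $\Sp_{2h}$, we find that $A_{h,r}^\vee=q^{-\delta_r}[W_r]$ as characters of $\GSp_{2h}$.

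Now restrict to $\mathbf G$ and take the part of degree $-mr\nu$. The right side of \eqref{eq:class} becomes the class of the stated symmetric algebra, with weight equal to cohomological degree.
\end{proof}

\begin{prop}\label{prop:IH}
Let $n=mr$. Every irreducible constituent of $\sI_n$ occurs in $\sK_n$. Moreover $\sI_n^i\cong\sB_r^i$ as $\Mod_\chi$-representations for all $i$ if $(r,d)=1$, and for $i<-2\delta_r+4(h-1)(r-1)-2$ in general.
\end{prop}

\begin{proof}
By Fact \ref{fact:DHS}, the complex $\varpi_*\mathbb D\QQ[-D_{n'}]$ is geometrically a direct sum of shifted semisimple perverse sheaves. Its perverse spectral sequence therefore degenerates. For $i\ge0$, the perverse cohomology sheaf in degree $2i$ has a canonical summand with full support. This summand is a Tate twist of $\IC$, because $\varpi$ is a $\GG_m$-gerbe over the stable locus.

The spectral sequence and these summands are defined over $k$. So, up to semisimplification,
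$$\sK_{n'}\cong(\sI_{n'}\otimes\CC[u])\oplus\mathsf R_{n'}$$
for a graded representation $\mathsf R_{n'}$. This proves the first claim.

We have $\delta_{a+b}-\delta_a-\delta_b=2(h-1)ab-1>0$. By Proposition \ref{prop:stack}, it follows that $\sI_{n'}$ vanishes unless $n'=mr'$ for some $r'$, and then it lives in degrees $\ge-2\delta_{r'}$.

The local system $\cL$ is multiplicative under direct sum. By Fact \ref{fact:DHS}, the graded vector space $\mathsf R_n$ is therefore a sum of subspaces of spaces
$$(\sI_{mr_1}\otimes\dots\otimes\sI_{mr_s})[-2i],\qquad s\ge2,\quad i\ge0,\quad\sum_j r_j=r,\quad r_jd/r\in\ZZ.$$
The terms of Proposition \ref{prop:stack} other than $\sB_r\otimes\CC[u]$ have the same form, with $\sB_{r_j}$ in place of $\sI_{mr_j}$.

If $(r,d)=1$ there are no such terms. In general $\delta_r-\sum_j\delta_{r_j}\ge2(h-1)(r-1)-1$, so they vanish in the stated range. In that range $\sI_n\otimes\CC[u]$ and $\sB_r\otimes\CC[u]$ have the same semisimplification. Cancel $\CC[u]$ by induction on the degree, and use the semisimplicity of $\sI_n$ and $\sB_r$.
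\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rep}]
The tensor product map $\check M\times T^*J\to M_{n,d}$ is the pullback of $[n]:J\to J$. A deck transformation $\gamma$ acts on $\check M$ by tensoring with $\gamma^{-1}$, and on $J$ by translation. Hence
\begin{equation}\label{eq:SLGL}
\sI_n\cong\Big(IH^*(\check M)_\chi\otimes\bigwedge\nolimits^{\!*}V_0\Big)[D_n+2].
\end{equation}
We also have $\bigwedge^*\tV=\bigwedge^*V_0\otimes\bigwedge^*P_\chi$ and $D_n+2-2\delta_r=2c$. Apply Proposition \ref{prop:IH}, and cancel $\bigwedge^*V_0$ by induction on the degree.
\end{proof}

We record the case $\chi=1$ in degree three. Tautological generation shows that $H^3(M_n^{\PGL}(\Sigma))$ is a quotient of $H^1(\Sigma)$. It surjects onto $H^3$ of the moduli space of stable bundles with fixed determinant of degree one, which has dimension $2g$ \cite{NR}. Since $4(g-1)(n-1)-2>3$ unless $g=n=2$, Theorem \ref{thm:rep} gives
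\begin{equation}\label{eq:H3}
IH^3(\check M)^\Gamma\cong H^1(\Sigma),\qquad\text{unless $g=n=2$ and $d$ is even.}
\end{equation}

\subsection{The kernel}
We will need the following description of the integral structure on $V_\chi$ (compare \cite[\S4]{Loo}).

\begin{lemma}\label{lem:lattice}
Let $n$ be prime, $\chi\ne1$ and $\zeta=e^{2\pi i/n}$. Let $\Lambda_\chi$ be $H_1(\Sigma,\ZZ[\zeta]_\chi)$ modulo torsion. Then $\Lambda_\chi$ is free of rank $2g-2$ with the standard skew-Hermitian intersection form, and $\Mod[n]$ acts trivially on $\Lambda_\chi/(1-\zeta)$.
\end{lemma}

\begin{proof}
Choose standard generators $a_i,b_i$ of $\pi_1(\Sigma)$ with $\chi(b_1)=\zeta$ and with $\chi$ trivial on the others. In the cellular complex, $b_1$ is the only $1$-cell with nonzero boundary, and the $2$-cell has boundary a unit times $(1-\zeta)a_1$. So $\Lambda_\chi$ has basis $a_2,b_2,\dots,a_g,b_g$. Reduction of coefficients identifies $\Lambda_\chi/(1-\zeta)$ equivariantly with $\ker\chi/\langle a_1\rangle$, which is a subquotient of $\Gamma$.
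\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
We first prove (2).

\emph{The condition is sufficient.} Let $f$ satisfy it. Every $\chi\in\hat\Gamma$ is a power of a character of order $n$. So $f$ acts on every $H^1(\Sigma_\chi)$ as a deck transformation $t$ with $t^d=1$. The rank $n$ part of the symmetric algebra in Proposition \ref{prop:stack} is a representation of $\mathbf G$ on which the deck group acts by $\chi^{-d}$. Thus $f$ acts trivially on it. By Proposition \ref{prop:IH} and semisimplicity, $f$ acts trivially on $\sI_n$. By \eqref{eq:SLGL}, it acts trivially on $IH^*(\check M)_\chi$.

\emph{The condition is necessary.} Let $f$ act trivially, and put $e:=-d\in\ZZ/n$. For $\chi$ of order $n$, Theorem \ref{thm:rep} reads
\begin{equation}\label{eq:top}
IH^{*+2c}(\check M)_\chi\cong\bigoplus_{\sum_j jk_j=e}\ \bigotimes_{j=1}^{n-1}\bigwedge\nolimits^{k_j}V_j.
\end{equation}
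This space is nonzero. So $f$ fixes every character of order $n$, and $f\in\Mod[n]$.

Assume that we are not in the exceptional case. By \eqref{eq:H3}, $f$ acts trivially on $V_0$. Fix $\chi$ of order $n$, and recall that $\dim V_j=2g-2\ge2$ for $j\neq0$.

Suppose first that $n=2$. If $d$ is odd, $f$ acts trivially on $V_1$. If $d$ is even, then $\dim V_1\ge4$ and $f$ acts trivially on $\bigwedge^2V_1$, so it acts on $V_1$ by $\pm1$. In both cases the condition holds.

Now let $n\ge3$ and $j\ne0$. The class $e-j$ is a sum of at most two elements of $\ZZ/n\setminus\{0,j\}$. This is clear unless $e-j=j$, and then we write $j=i+(j-i)$ for any $i\ne0,j$. Hence $V_j$ is a tensor factor of a nonzero summand of \eqref{eq:top}, and $f$ acts on it by a scalar $\lambda_j$. Put $\lambda_0=1$. The intersection form gives $\lambda_{-j}=\lambda_j^{-1}$. The summands with $\sum k_j\le3$ and all $k_j\le2$ give
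$$\lambda_e=1,\qquad\lambda_j\lambda_{e-j}=1\ \text{ for all }j,\qquad\lambda_i\lambda_j\lambda_{e-i-j}=1\ \text{ for }i\ne j.$$
Therefore $\lambda_{i+j}=\lambda_i\lambda_j$ whenever $i\ne j$.

If $n\ge4$, the case $(i,j)=(2,-1)$ gives $\lambda_2=\lambda_1^2$, so $j\mapsto\lambda_j$ is a character of $\ZZ/n$. If $n=3$, Lemma \ref{lem:lattice} shows that $\lambda_1$ is a unit of $\ZZ[\zeta]$ congruent to $1$ modulo $1-\zeta$. So $\lambda_1^3=1$, and again $j\mapsto\lambda_j$ is a character. Thus $f$ acts on $\tV$ as a deck transformation $t$, and $\lambda_e=1$ says that $t^d=1$.

\emph{The exceptional case.} Let $g=n=2$ and let $d$ be even. We have seen that the kernel lies in $\Mod[2]$. For each of the $15$ nontrivial characters, \eqref{eq:top} is $\bigwedge^0V_1\oplus\bigwedge^2V_1$, placed in degrees $4$ and $6$ of $IH^*(\check M)$. The group $\Mod[2]$ acts trivially on it, because $V_1$ is a symplectic plane.

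The intersection Poincar\'e polynomial of $\check M$ is $1+t^2+17t^4+17t^6$ \cite{FM}. So $IH^*(\check M)^\Gamma$ has dimension at most two in each degree. By Propositions \ref{prop:stack} and \ref{prop:IH}, it is a sum of algebraic representations of $\Sp_4$, and is therefore trivial. This proves (2).

If $(n,d)=1$, the condition in (2) says that $f\in\Mod[n]$ acts trivially on every $V_\chi$. A mapping class acting trivially on $H^1(\tS)$ preserves each $V_\chi$, so it automatically lies in $\Mod[n]$. This proves (1).
\end{proof}

\subsection{The Zariski closure and genus two}

\begin{prop}\label{prop:dense}
For $g=2$ and every $n\geq2$, the algebraic monodromy group of $H^1(\tS,\CC)$ is $\Sp_4\times\prod\SL(V_\chi)$. The product runs over the sets $\{\chi,\chi^{-1}\}$ with $\chi\ne1$.
\end{prop}

\begin{proof}
The Lie algebra $\mathfrak g$ of this group is semisimple \cite[\S4.2]{Del71}, so it lies in $\mathfrak{sp}_4\oplus\bigoplus\mathfrak{sl}(V_\chi)$. By Goursat's lemma, it suffices to show that $\mathfrak g$ surjects onto each factor and each pair of factors. It surjects onto $\mathfrak{sp}_4$.

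Let $\chi$ have order $m>1$, and put $\zeta=e^{2\pi i/m}$. By \cite[Theorem 2.4]{Loo}, the image of $\Mod_\chi$ on the associated lattice $\ZZ[\zeta]^2$ consists of the unitary transformations whose determinant is an even power of $\zeta$. It therefore contains $\SL_2(\ZZ[\zeta+\zeta^{-1}])$. So $\mathfrak g$ surjects onto the sum of the factors indexed by the generators of $\langle\chi\rangle$.

Since $\mathfrak{sp}_4\not\cong\mathfrak{sl}_2$, it remains to treat nontrivial characters $\chi,\psi$ generating different subgroups. We may assume that $\psi\notin\langle\chi\rangle$, that is, $\psi$ is nontrivial on $\ker\chi$. Choose a symplectic basis such that $\chi$ is trivial on $a_1,a_2,b_2$. Then $\ker\chi$ is generated by the primitive classes
$$a_2,\quad b_2,\quad a_1+a_2,\quad mb_1+a_2.$$
Each is orthogonal to $b_1$ or to $b_1-b_2$, on which $\chi$ is nontrivial. Hence there is a nonseparating simple closed curve $a$ such that $\chi(a)=1$, $\psi(a)\ne1$, and $\chi$ is nontrivial on $a^\perp\subset\Gamma$.

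The power $T_a^n$ of the Dehn twist lifts to the multitwist along the preimage of $a$. It acts unipotently on $H_1(\tS,\CC)$, and the image of $T_a^n-1$ is the span of the components of this preimage. That span is the cokernel of the boundary map $\CC[\Gamma/a^\perp]\to\CC[\Gamma/\langle a\rangle]$. It contains $\chi^{\pm1}$ and does not contain $\psi^{\pm1}$. So $T_a^n$ is a nontrivial unipotent on $V_\chi$ and is trivial on $V_\psi$. The image of $\mathfrak g$ in $\mathfrak{sl}(V_\chi)\oplus\mathfrak{sl}(V_\psi)$ is therefore not a graph, so it is everything.
\end{proof}

\begin{prop}\label{prop:thin}
If $g=2$ and $(n,6)\ne1$, the image of $\Mod$ in $\GL(H^1(\tS,\ZZ))$ is not arithmetic.
\end{prop}

\begin{proof}
Arithmeticity passes to rational subrepresentations, so we may assume $n\in\{2,3\}$. There are $N=15$, respectively $N=40$, sets $\{\chi,\chi^{-1}\}$ with $\chi\ne1$.

We claim that $\Mod[n]$ acts projectively on each $\Lambda_\chi$ through the principal congruence subgroup $\bar\Gamma(n)\subset\mathrm{PSL}_2(\ZZ)$. For $n=2$ this is Lemma \ref{lem:lattice}. For $n=3$, a matrix $A$ preserving the standard skew-Hermitian form satisfies $\bar A=A/\det A$. After multiplying by a cube root of unity, we may assume $\det A=\pm1$. The value $-1$ is impossible, since the entries would then lie in $\sqrt{-3}\,\ZZ$. So $A\in\SL_2(\ZZ)$, and Lemma \ref{lem:lattice} gives $A\equiv1\pmod3$.

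Point pushing acts by scalars on each $\Lambda_\chi$. We thus get a homomorphism $\Mod(\Sigma)[n]\to\bar\Gamma(n)^N$ from the level $n$ mapping class group of the closed surface. If the monodromy were arithmetic, its image would have finite index, by Proposition \ref{prop:dense}. The group $\bar\Gamma(n)$ is free of rank $n$. So the first Betti number of $\Mod(\Sigma)[n]$ would be at least $nN$, which is $30$, respectively $120$.

On the other hand, congruence subgroups of $\Sp_4(\ZZ)$ have finite abelianization, and the genus two Torelli group is generated by separating twists \cite{Pow}. The first Betti number is therefore at most the number of $\Mod(\Sigma)[n]$-orbits of separating curves. This number is
$$\frac{|\Sp_4(\FF_n)|}{2\,|\SL_2(\FF_n)|^2}=10,\ \text{respectively }45,$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:monodromy}]
For $\chi\ne1$, Theorem \ref{thm:rep} gives $H^{2c+1}(\check M)_\chi\cong V_{\chi^{-d}}$, and $\chi^{-d}$ has the same stabilizer as $\chi$. By induction from stabilizers and \eqref{eq:H3}, $H^1(\tS,\CC)$ is a $\Mod$-subrepresentation of $H^*(\check M,\CC)$.

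Let $\mathcal G$ be the Zariski closure of the image of $\Mod$ in $\GL(H^1(\tS,\QQ))\times\GL(H^*(\check M,\QQ))$. We have just shown that its second projection is injective. An element in the kernel of the first projection preserves every $V_\chi$, so it lies in the closure of $\Mod[n]$. By Theorem \ref{thm:rep}, the action of $\Mod[n]$ on $H^*(\check M,\CC)$ is the restriction of an algebraic representation of $\Sp_\Gamma(H^1(\tS,\CC))$. So the first projection is injective too, and the two closures are isomorphic over $\QQ$.

If $g>2$ or $(n,6)=1$, Looijenga \cite[Corollary 2.6]{Loo} proved that a finite index subgroup of $\Mod$ has as its image an arithmetic subgroup of the commutator subgroup of $\Sp_\Gamma(H^1(\tS,\QQ))$. This image is Zariski dense, as noted in \cite[\S3]{Lar}. Propositions \ref{prop:dense} and \ref{prop:thin} cover the other cases.
\end{proof}

\subsection{Comparison with the character variety}\label{subsec:betti}
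Larsen \cite[\S3.1]{Lar} showed that, for $(n,d)=1$, the monodromy on the Higgs side and the action on the character variety agree on a finite index subgroup. We need agreement on the whole group. We get it by normalizing Larsen's construction along the unitary locus.

\begin{prop}
For all $d$, there is an isomorphism $IH^*(M^{\SL},\QQ)\cong IH^*(\check M,\QQ)$ which is equivariant for both $\Gamma$ and $\Mod$.
\end{prop}

\begin{proof}
Let $\mathcal T$ be the Teichm\"uller space of $(\Sigma,p)$. Simpson's relative nonabelian Hodge correspondence for $\PGL_n$ \cite[\S9]{Sim} gives a $\Mod$-equivariant homeomorphism over $\mathcal T$ from $\mathcal T\times M^{\SL}/\Gamma$ to the family of spaces $\check M/\Gamma$. Over each point of $\mathcal T$ it lifts to a $\Gamma$-equivariant homeomorphism $M^{\SL}\cong\check M$.

Let $U\subset M^{\SL}/\Gamma$ be the image of the irreducible representations with trivial stabilizer in $\Gamma$, and let $U^u\subset U$ be its unitary part. By the Narasimhan--Seshadri theorem, $U^u$ is the image of the free locus of $\Gamma$ in the irreducible variety of stable bundles with determinant $\cO(dp)$. That variety has dimension $(g-1)(n^2-1)$. The fixed points of an element of order $m>1$ are direct images from a cyclic cover, and they depend on $(g-1)(n^2/m-1)$ parameters. So $U^u$ is nonempty and connected. Since $M^{\SL}$ is irreducible, $U$ is dense and connected.

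The two families restrict to two $\Mod$-equivariant $\Gamma$-covers of $\mathcal T\times U$. The $\chi$-part of the intersection cohomology of either space is the intersection cohomology of the quotient by $\Gamma$, with coefficients in the $\chi$-eigensheaf of the corresponding cover of $U$. Intersection cohomology with local coefficients is a topological invariant. It therefore suffices to find a $\Mod$-equivariant isomorphism of the two covers.

The covers are isomorphic over one point of $\mathcal T$, and $\mathcal T$ is contractible. So there is an isomorphism $\Phi$ of $\Gamma$-covers, unique up to $\Gamma$.

Over $\mathcal T\times U^u$ there is also an explicit isomorphism $\Psi$. It sends a unitary local system on $C\setminus p$ to its Deligne extension with residue $-d/n$, with zero Higgs field. The determinant of this extension is the extension of the trivial connection with residue $-d$, which is $\cO(dp)$. The map $\Psi$ is continuous and lifts the $\PGL_n$ correspondence. It involves no choices, so it commutes with $\Mod$.

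As $\mathcal T\times U^u$ is connected, we may adjust $\Phi$ by an element of $\Gamma$ so that it extends $\Psi$. For $f\in\Mod$, the isomorphism $f^{-1}\Phi f$ also extends $\Psi$. Since $\mathcal T\times U$ is connected, $f^{-1}\Phi f=\Phi$.
\end{proof}

This completes the proofs of Theorems \ref{thm:kernel} and \ref{thm:rep} and of Corollary \ref{cor:monodromy}.

\end{document}
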